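\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\e}{\textup{\textsf{e}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}

\title{Coloring graphs with no $K_t$ minor using $(7/2+o(1))t$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hadwiger's conjecture was disproved in 2026, and its linear relaxation was proved in the same year. The best upper bound so far on the chromatic number of graphs with no $K_t$ minor is $30t$, due to Postle and Wood. We prove that these graphs are $(7/2+o(1))t$-colorable, and in fact $(7/2+o(1))t$-choosable. By a construction of Steiner, the constant for choosability cannot be reduced below $2$.
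\end{abstract}

\section{Introduction}

We consider finite graphs without loops or parallel edges. A graph has a \emph{$K_t$ minor} if it contains $t$ disjoint connected subgraphs, every two of which are joined by an edge. For over eighty years, work on coloring graphs without such a minor was directed at the following statement.

\begin{conj}[Hadwiger~\cite{Had}]
Graphs with no $K_t$ minor are $(t-1)$-colorable.
\end{conj}

OpenAI~\cite{OAIa} recently showed that it fails for large $t$. A modification of their construction by Ryan (see~\cite[Section 1.1]{PW}) shows that $(3/2-o(1))t$ colors may be needed.

Upper bounds have also moved quickly. The bound $O(t\sqrt{\log t})$ of Kostochka~\cite{Kos} and Thomason~\cite{Tho} was first improved by Norin, Postle and Song~\cite{NPS}, to $t(\log t)^{1/4+o(1)}$. Delcourt and Postle~\cite{DP} obtained $O(t\log\log t)$ and reduced the problem of finding a linear bound to small graphs. After further progress by Lin~\cite{Lin} and by Liu and Luo~\cite{LL}, a linear bound was proved by Norin and Steiner~\cite{NS}. OpenAI~\cite{OAIb} extended it to list coloring; see also Gu and Xu~\cite{GX}. The best constant we know of is the following.

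\begin{thm}[Postle and Wood~\cite{PW}]\label{t:PW}
Graphs with no $K_{t+1}$ minor are $30t$-colorable.
\end{thm}

The first version of~\cite{PW} gave the constant $200$, and $219$ for list coloring.

Given sets $L(v)$ of colors, an \emph{$L$-coloring} is a proper coloring in which every vertex $v$ receives a color from $L(v)$. A graph is \emph{$k$-choosable} if it has an $L$-coloring whenever all lists have size at least $k$. Steiner~\cite{SteL} constructed graphs with no $K_t$ minor that are not $(2-o(1))t$-choosable. In the other direction, Reed and Seymour~\cite{RS} proved that graphs with no $K_t$ minor have fractional chromatic number at most $2(t-1)$. The natural target is therefore an asymptotic form of a question from~\cite{SteL}.

\begin{que}\label{q:two}
Is every graph with no $K_t$ minor $(2+o(1))t$-choosable?
\end{que}

We do not settle Question~\ref{q:two}, but we come within a factor of $7/4$.

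\begin{thm}\label{t:main}
For every $\eps>0$ and all sufficiently large $t$, every graph with no $K_t$ minor is $(7/2+\eps)t$-choosable, and hence $(7/2+\eps)t$-colorable.
\end{thm}

Unlike Theorem~\ref{t:PW}, this says nothing about small $t$. The proof does not use the earlier linear bounds or the reduction of Delcourt and Postle. In Section~\ref{s:outline} we deduce Theorem~\ref{t:main} from two results:
\begin{itemize}
\item Theorem~\ref{t:small}, by which a random sample of density $p$ from a small graph with no $K_t$ minor is $(5/2+o(1))pt$-choosable, and
\item Theorem~\ref{t:tiles}, which covers a graph of moderate maximum degree, almost evenly, by sets that can be colored one small piece at a time.
\end{itemize}
Sections~\ref{s:spread} and~\ref{s:color} contain the proof of the first, and Section~\ref{s:tiles} that of the second. Section~\ref{s:remarks} records two consequences and explains where we lose against Question~\ref{q:two}.

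\subsubsection*{Notation}

We write $\e(G)$ for the number of edges of $G$, $\e(A,B)$ for the number of edges between disjoint sets $A$ and $B$, and $\alpha(G)$ for the independence number. For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. A set is \emph{connected} if it induces a connected graph. For a weight function $w$ we put $w(X)=\sum_{v\in X}w(v)$. Logarithms are natural unless a base is shown.

\emph{In every statement, $t$ is sufficiently large in terms of the constants that appear in it.} Throughout,
$$m=\lfloor t^{1/1000}\rfloor,$$
and a graph is \emph{small} if it has at most $tm$ vertices. We freely use the minimax theorem, the Chernoff bound, the bounded differences inequality, the symmetric Local Lemma (see~\cite{AS}), and Tur\'an's bound $\alpha(G)\ge n^2/(n+2\e(G))$ for $n$-vertex graphs.

\section{Outline of the proof}\label{s:outline}

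\subsubsection*{Small graphs.}

We will color each small graph a little at a time, so we need a bound for random samples.

\begin{thm}\label{t:small}
Let $\eps>0$, and let $G$ be a small graph with no $K_t$ minor. Let $R\subseteq V(G)$ contain each vertex $v$ independently with probability $p_v\ge(\log t)^{-4}$. Then with probability at least $1-e^{-\sqrt t}$, the graph $G[R]$ has an $L$-coloring for every $L$ such that $|L(v)|\ge(5/2+\eps)p_vt$ for all $v\in R$.
\end{thm}

Taking $p_v=1$ shows that small graphs with no $K_t$ minor are $(5/2+o(1))t$-choosable. For comparison, Norin and Steiner~\cite{NS} proved $(4+o(1))t$-colorability for graphs with at most $t(\log t)^{1/2-\eps}$ vertices.

\subsubsection*{Graphs of bounded degree.}

A \emph{tile} of a graph $H$ is a set $U\subseteq V(H)$ with an ordered partition into \emph{parts} of size at most $tm$, such that every vertex of $U$ has at most $t/\log^5t$ neighbors in earlier parts.

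\begin{thm}\label{t:tiles}
For all $\eps,K>0$ there exists $C$ such that for large $t$ the following holds with some $q\in[\log t,\log^3t]$. Every graph $H$ with no $K_t$ minor and maximum degree at most $t\log^Kt$ has a family $\mc U$ of tiles, with repetitions allowed, such that
\begin{description}
\item[(i)] $|N[U]|\le t^C$ for every $U\in\mc U$, and
\item[(ii)] every vertex lies in at least $q$ tiles, and lies in $N[U]$ for at most $(1+\eps)q$ tiles $U$.
\end{description}
\end{thm}

\subsubsection*{Levels.}

To deal with vertices of large degree we use two density bounds.

\begin{thm}[Kostochka~\cite{Kos}]\label{t:density}
For $t\ge2$, an $n$-vertex graph with no $K_t$ minor has at most $3.2\,nt\sqrt{\log t}$ edges.
\end{thm}

\begin{thm}[Norin and Postle~\cite{NP}]\label{t:bip}
There is a constant $C$ such that for $t\ge3$, every bipartite graph with parts $A,B$ and no $K_t$ minor has at most $Ct\sqrt{\log t}\sqrt{|A||B|}+(t-2)(|A|+|B|)$ edges.
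\end{thm}

The next lemma plays the role of the islands of Dvo\v{r}\'ak and Norin~\cite{DN}. It is easier to prove, because it does not restrict the edges between consecutive levels to $O(t)$ per vertex.

\begin{lem}\label{l:levels}
Let $\eps>0$, let $Q$ be a positive integer, and let $G$ have no $K_t$ minor. There is a function $\lambda:V(G)\to\mathbb Z$ such that every vertex $v$ has
\begin{description}
\item[(i)] at most $(1+\eps)t$ neighbors $u$ with $\lambda(u)\ge\lambda(v)+2$, and
\item[(ii)] at most $t(\log t)^{3Q+4}$ neighbors $u$ with $\lambda(u)\ge\lambda(v)-Q$.
\end{description}
\end{lem}

\begin{proof}
Start with $\lambda=0$. While some vertex $v$ violates (i) or (ii), increase $\lambda(v)$ by one. The sets $V_i=\{v:\lambda(v)\ge i\}$ only grow. So at any moment, for $i\ge1$, each vertex of $V_i$ has more than $(1+\eps)t$ neighbors in $V_{i+1}$ or more than $t(\log t)^{3Q+4}$ neighbors in $V_{i-Q-1}$.

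By Theorem~\ref{t:bip} with $B=V_{i+1}$, there are at most $|V_{i+1}|\log^2t$ vertices of the first kind. Bounding those of the second kind by Theorem~\ref{t:density}, we get
$$|V_i|\le|V_{i+1}|\log^2t+6.4(\log t)^{-3Q-7/2}|V_{i-Q-1}|.$$
Let $S=\max_{i\in\mathbb Z}(\log t)^{3i}|V_i|$. The inequality gives $(\log t)^{3i}|V_i|\le S/2$ for $i\ge1$, and so $S=|V(G)|$. Thus $\lambda$ stays bounded and the procedure stops.
\end{proof}

We now sweep through the levels from top to bottom, giving each vertex several opportunities to be colored.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $0<\eps\le1/100$, let $G$ have no $K_t$ minor, and let $|L(v)|\ge(7/2+31\eps)t$ for all $v$. It suffices to find an $L$-coloring. Put $\beta=e^{-(1+3\eps)\eps}$, fix an integer $Q$ with $\beta^Q\le\eps$, and let
$$\pi_a=\frac{(1-\beta)\beta^a}{1-\beta^Q}\le\frac{(1+3\eps)\eps}{1-\eps}\,\beta^a\qquad(0\le a<Q).$$
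These numbers sum to one. Take $\lambda$ from Lemma~\ref{l:levels}, and for $i\in\mathbb Z$ let $H_i$ be induced by the vertices with $i-1\le\lambda(v)\le i+Q-1$. Theorem~\ref{t:tiles} with $K=3Q+4$ gives a family $\mc U_i$ of tiles of $H_i$, with the same $C$ and $q$ for all $i$.

Independently, each vertex $v$ picks $a$ with probability $\pi_a$, and then \emph{joins} a uniformly random tile of $\mc U_{\lambda(v)-a}$ that contains it. Consider a part of a tile $U\in\mc U_i$. A vertex $v$ of this part with $\lambda(v)=i+a\ge i$ joins $U$ with probability between $(\log t)^{-4}$ and $\pi_a/q$, and the other vertices never join $U$. By Theorem~\ref{t:small}, with probability at least $1-e^{-\sqrt t}$,
\begin{equation}\label{e:part}
\text{the vertices of the part that join $U$ are colorable from any lists of sizes }\left(\tfrac52+\eps\right)\tfrac{\pi_a}qt,
\end{equation}
where $a=\lambda(v)-i$ depends on the vertex. Each such event shares vertices with at most $2(Q+1)q\,tm$ others. By the Local Lemma we may fix the choices so that \eqref{e:part} holds for all parts of all tiles.

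Process the families $\mc U_i$ in decreasing order of $i$, and the tiles in each family in any order. Every uncolored vertex $v$ keeps a current list $L'(v)$, initially $L(v)$. To process $U\in\mc U_i$, do the following.
\begin{enumerate}
\item Choose a set $\Pi$ of colors that contains between a $(1-\eps)\eps/q$ and a $(1+\eps)\eps/q$ fraction of $L'(v)$, for every uncolored $v\in N_{H_i}[U]$.
\item Properly color the vertices $v$ that joined $U$ from the lists $L'(v)\cap\Pi$, one part at a time.
\item Delete $\Pi$ from $L'(v)$ for all $v\in N_{H_i}[U]$. For every $v$ with $\lambda(v)\le i-2$, delete from $L'(v)$ the colors just given to its neighbors.
\end{enumerate}
All vertices with $\lambda(v)\ge i+Q$ are colored before $\mc U_i$ is reached. So $L'(v)$ never contains the color of a neighbor of $v$ at the start of a tile, and the coloring is proper. It remains to check that steps 1 and 2 are possible.

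Before $\mc U_{\lambda(v)+1}$ is reached, $v$ loses at most $(1+\eps)t$ colors, by Lemma~\ref{l:levels}(i). Each subsequent family multiplies $|L'(v)|$ by at least $(1-(1+\eps)\eps/q)^{(1+\eps)q}\ge\beta$. Hence, while $\mc U_{\lambda(v)-a}$ is processed, where $-1\le a<Q$, we have $|L'(v)|\ge(5/2+30\eps)\beta^{a+2}t$. As $|N_{H_i}[U]|\le t^C$, the Chernoff bound shows that a random set $\Pi$ of density $\eps/q$ works in step 1.

In step 2, the number of colors in $L'(v)\cap\Pi$ not used on neighbors of $v$ in earlier parts is at least
$$(1-\eps)\frac\eps q\left(\frac52+30\eps\right)\beta^{a+2}t-\frac t{\log^5t}\ge\left(\frac52+\eps\right)\frac{\pi_a}qt,$$
because $(1-\eps)^2\beta^2(5/2+30\eps)>(5/2+\eps)(1+3\eps)$. So \eqref{e:part} applies.
\end{proof}

\section{Building a spread sequence}\label{s:spread}

Norin and Steiner~\cite{NS} showed that a fractional coloring of a very small graph can be rounded if no two vertices are too likely to share a color. We need a stronger property of this kind.

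Let $\ell=2m^2$. A random sequence $I=(v_1,\dots,v_\ell)$ with entries in $V(G)\cup\{*\}$ is \emph{$\Lambda$-spread} if its entries other than the \emph{blank} $*$ are distinct and pairwise non-adjacent, and
$$\PP(v_j=v\mid v_1,\dots,v_{j-1})\le\Lambda\qquad\text{for all }j\le\ell\text{ and }v\in V(G).$$
We also write $I$ for the set of non-blank entries, and call $\mu(v)=\PP(v\in I)$ the \emph{profile} of $I$.

By averaging, it is enough to check the displayed bound conditionally on any history that determines $v_1,\dots,v_{j-1}$. In particular, by turning entries into blanks independently, we can lower the profile to any smaller non-negative function. Note also that the laws of $\Lambda$-spread sequences form a polytope.

\begin{thm}\label{t:spread}
Let $\eps>0$, and let $G$ be a small graph with no $K_t$ minor and $\alpha(G)\le m^2$. Then $G$ has an $m^{-40}$-spread sequence whose profile is at least $1/((5/2+\eps)t)$ on all but at most $t/m$ vertices.
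\end{thm}

Following Duchet and Meyniel~\cite{DM} and Reed and Seymour~\cite{RS}, we partition most of $G$ into connected sets, called \emph{eggs} as in~\cite{RS}, each containing a heavy independent set, its \emph{yolk}. The new requirement is that each yolk vertex be picked at random from many candidates. In this section $G$ is as in Theorem~\ref{t:spread}, and
$$\Delta=m^{40},\qquad s=t/m^{10},\qquad M=t/m^{15}.$$

\subsection{Finding an egg}

Let $\mc S$ be a family of non-empty sequences of distinct vertices. We say that $\mc S$ \emph{can be sampled} if there is a procedure that always produces a member of $\mc S$, one vertex at a time, picking each vertex uniformly from a set of at least $\Delta$ vertices determined by the earlier picks. If $F$ assigns a set of vertices to each sequence, then $(y_1,\dots,y_r)$ \emph{avoids} $F$ if $y_j\notin F(y_1,\dots,y_{j-1})$ for all $j$.

\begin{lem}\label{l:game}
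If $\mc S$ cannot be sampled, then there exists $F$, all of whose values have size less than $\Delta$, such that no member of $\mc S$ avoids $F$.
\end{lem}

\begin{proof}
By downward induction on length, call a sequence of distinct vertices \emph{good} if it lies in $\mc S$ or has at least $\Delta$ good extensions by one vertex. If the empty sequence is good, then $\mc S$ can be sampled. Otherwise let $F(\sigma)=\{v:\sigma v\text{ is good}\}$ when $\sigma$ is not good, and $F(\sigma)=\emptyset$ when it is. A sequence avoiding $F$ is then never good.
\end{proof}

Fix a weight function $w>0$, a set $D\subseteq V(G)$, and a collection $\mc L$ of connected sets disjoint from $D$. Let $Y$ be a non-empty sequence of distinct, pairwise non-adjacent vertices of $D$. A \emph{shell} of $Y$ is a set $Z$ with $Y\subseteq Z\subseteq D$ and $w(Z)\le\frac52w(Y)$. We define the following families.
\begin{itemize}
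\item For $X\in\mc L$, the family $\mc S_X$ consists of those $Y$ that are disjoint from $N(X)$ and have a shell $Z$ such that $X\cup Z$ is connected.
\item The family $\mc S_0$ consists of those $Y$ that have a connected shell meeting $N(X)$ for every $X\in\mc L$.
\end{itemize}

\begin{lem}\label{l:egg}
Suppose that $|\mc L|<t$, that $w$ takes at most $m$ values, and that
\begin{description}
\item[(a)] $\e(A,D\setminus A)>s\min\{|A|,|D\setminus A|\}$ whenever $\emptyset\ne A\subsetneq D$,
\item[(b)] the maximum of $w$ on $D$ is attained by at least $M$ vertices, and
\item[(c)] $|N(X)\cap D|\ge M$ for every $X\in\mc L$.
\end{description}
Then $\mc S_0$, or $\mc S_X$ for some $X\in\mc L$, can be sampled.
\end{lem}

\begin{proof}
Suppose not, and let $F_0$ and $F_X$ be given by Lemma~\ref{l:game}. Scale $w$ so that its maximum on $D$ is $1$.

For disjoint sets $S,B\subseteq D$, a \emph{route} from $S$ is an induced path $r_1\dots r_l$ in $G[D\setminus(S\cup B)]$ on which $r_1$, and no other vertex, has a neighbor in $S$. Since $\alpha(G)\le m^2$, we have $l\le2m^2$.

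\begin{claim}\label{c:route}
Let $S\ne\emptyset$, let $|B|\ge M$ and let $\e(S,B)=0$. Let $\Phi$ assign at most $t^{3/4}$ vertices to each sequence. Then some route from $S$ avoids $\Phi$ and ends at a vertex with at least $t^{3/4}$ neighbors in $B$.
\end{claim}

\begin{proof}
Suppose not. Let $A$ consist of $S$ and all vertices on routes avoiding $\Phi$. As $B\subseteq D\setminus A$, condition (a) gives a vertex $v\in A$ with more than $sM/(tm)=t/m^{26}$ neighbors in $D\setminus A$. Fewer than $t^{3/4}$ of them are in $B$. Let $\rho$ be a route that avoids $\Phi$ and ends at $v$, or the empty sequence if $v\in S$.

Since $(2m^2+2)t^{3/4}<t/m^{26}$, some neighbor $u\in D\setminus(A\cup B)$ of $v$ lies outside $\Phi(\rho')$ for every initial segment $\rho'$ of $\rho$. If $u$ has a neighbor in $S$, then $(u)$ is a route avoiding $\Phi$. Otherwise we obtain such a route by cutting $\rho$ at the first neighbor of $u$ and appending $u$. In both cases $u\in A$, a contradiction.
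\end{proof}

By (b) and Tur\'an's bound, there is a non-empty set $K\subseteq D\setminus F_0(\emptyset)$ of vertices of weight $1$ such that $G[K]$ has minimum degree at least $t/m^{18}$.

Suppose first that $K\subseteq N(X)\cup F_X(\emptyset)$ for every $X\in\mc L$. As $G[K]$ has more than $t\Delta^2$ edges, it has an edge $uu'$ that meets $N(X)$ for every $X\in\mc L$. Then $\{u,u'\}$ is a shell showing that $(u)\in\mc S_0$. But $(u)$ avoids $F_0$, a contradiction.

So there is $X\in\mc L$ such that $K'=K\setminus(N(X)\cup F_X(\emptyset))$ is non-empty. Let $B=N(X)\cap D$. We have $\e(K',B)=0$, since an edge $ub$ with $u\in K'$ and $b\in B$ would be a shell showing that $(u)\in\mc S_X$. It follows that $|K'|\ge t/m^{18}-\Delta\ge t/m^{19}$.

Call a vertex \emph{poor} if it has fewer than $t^{2/3}$ neighbors in $K'$. By averaging, some $u\in K'$ has at most $t^{2/3}m^{20}$ poor neighbors. Claim~\ref{c:route} with $S=\{u\}$ gives a route $r_1\dots r_l$ such that $r_1$ is not poor, both
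$$Y_1=(r_1,r_3,r_5,\dots)\qquad\text{and}\qquad Y_2=(u,r_2,r_4,\dots)$$
avoid $F_X$, and $r_l$ has at least $t^{3/4}$ neighbors in $B$. Let $J$ be the vertex set of this route. Let $A_0\subseteq K'$ be a set of at least $t^{2/3}$ neighbors of $r_1$. Let $B_0\subseteq B$ be a set of at least $t^{2/3}$ neighbors of $r_l$, all of the same weight $x\le1$.

Neither $Y_1$ nor $Y_2$ lies in $\mc S_X$. So for $b\in B_0$, the set $J\cup\{b\}$ is not a shell of $Y_1$, and $J\cup\{b,u\}$ is not a shell of $Y_2$. That is,
$$w(J)+x>\tfrac52w(Y_1)\qquad\text{and}\qquad w(J)+x+1>\tfrac52w(Y_2).$$
Adding these and using $w(Y_1)+w(Y_2)=w(J)+1$, we obtain
\begin{equation}\label{e:J}
w(J)<4x-3.
\end{equation}

\begin{claim}\label{c:pair}
If $X'\in\mc L$ and $(a,b)\in A_0\times B_0$ avoids $F_{X'}$, then $a\in N(X')$ or $b\in N(X')$.
\end{claim}

\begin{proof}
Suppose not, and let $B'=N(X')\cap D$. Recall that $a$ and $b$ are distinct and non-adjacent. If one of them has a neighbor $b^*\in B'$, let $P=\emptyset$. Otherwise Claim~\ref{c:route}, applied to $\{a,b\}$ and $B'$, gives a route $P=r'_1\dots r'_k$ whose last vertex has a neighbor $b^*\in B'$, such that both $(a,b,r'_2,r'_4,\dots)$ and $(a,b,r'_3,r'_5,\dots)$ avoid $F_{X'}$. Let $Y$ be the heavier of these two sequences, or $(a,b)$ if $P=\emptyset$.

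Write $w(Y)=1+x+y$, so that $w(P)\le1+2y$. The set $Z=J\cup P\cup\{a,b,b^*\}$ is connected and meets $N(X')$. By \eqref{e:J},
$$w(Z)\le(4x-3)+(1+2y)+(1+x+1)=5x+2y\le\tfrac52w(Y).$$
So $Y\in\mc S_{X'}$, although $Y$ avoids $F_{X'}$, a contradiction.
\end{proof}

Pick $(a,b)$ and $(a',b')$ independently and uniformly from $A_0\times B_0$. Each pair fails to avoid a given $F_{X'}$ or $F_0$ with probability at most $\eta=2\Delta t^{-2/3}$. Since $\eta+t\eta^2<1$, there is an outcome in which $(a,b)$ avoids $F_0$ and, for every $X'\in\mc L$, at least one of the two pairs avoids $F_{X'}$. By Claim~\ref{c:pair}, the connected set $Z=J\cup\{a,a',b,b'\}$ meets every $N(X')$. By \eqref{e:J},
$$w(Z)\le6x-1\le\tfrac52(1+x).$$
Thus $(a,b)\in\mc S_0$, contrary to the choice of $F_0$.
\end{proof}

\subsection{Partitioning into eggs}

\begin{proof}[Proof of Theorem~\ref{t:spread}]
Fix a small $\delta>0$ and put $k=\frac52(1+\delta)^2t$. We show that for every $w_0:V(G)\to[0,1]$ there is a $\Delta^{-1}$-spread sequence $I$ with
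\begin{equation}\label{e:goal}
k\,\EE w_0(I)\ge w_0(V(G))-t/m^2.
\end{equation}
The minimax theorem then gives one such sequence whose profile satisfies $\sum_v\max\{0,1-k\mu(v)\}\le t/m^2$. So $\mu(v)\ge(1-\delta)/k$ for all but at most $t/m$ vertices, and the theorem follows.

Delete the vertices with $w_0(v)<1/t$, whose total weight is at most $m$. Round the other weights down to integer powers of $1+\delta$. The resulting function $w$ takes at most $m$ values.

We maintain a partition of the unused vertices into \emph{regions}, and a collection of disjoint connected eggs. Each region $D$ has a list $\mc L(D)$ of eggs, every two of which are joined by an edge. In particular $|\mc L(D)|<t$. We start with one region and no eggs. While a non-empty region $D$ remains, we apply to it the first possible rule.
\begin{enumerate}
\item If Lemma~\ref{l:egg}(a) fails for some $A$, split $D$ into $A$ and $D\setminus A$. Both inherit $\mc L(D)$. The edges between them are declared \emph{cut}.
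\item If (b) fails, \emph{discard} the vertices of maximum weight in $D$.
\item If (c) fails for some $X\in\mc L(D)$, \emph{drop} $X$ from $\mc L(D)$. The edges between the current yolk of $X$ and $D$ are declared \emph{dropped}.
\item Otherwise sample $Y$ from one of the families in Lemma~\ref{l:egg}, and remove a corresponding shell $Z$ from $D$. If the family is $\mc S_X$, add $Z$ to $X$ and $Y$ to the yolk of $X$. If it is $\mc S_0$, make $Z$ a new egg with yolk $Y$, and add it to $\mc L(D)$.
\end{enumerate}
The process terminates. Every yolk is independent and carries at least $2/5$ of the weight of its egg.

\emph{Counting the losses.} A vertex is on the smaller side of at most $\log_2(tm)$ splits, so at most $s\,tm\log_2(tm)\le t^2/m^8$ edges are cut. The vertices discarded from one-vertex regions span only cut edges, so by Tur\'an's bound there are at most $2t/m^3$ of them.

Every other region to which rule 2 or 3 is applied satisfies (a), and so has more than $s$ vertices. The regions from which a given weight is discarded are pairwise disjoint, as are the regions in which a given egg is dropped. In each case there are at most $tm/s=m^{11}$ of them. Hence at most $m\cdot m^{11}M=t/m^3$ further vertices are discarded, and at most $tm\cdot m^{11}M=t^2/m^3$ edges are dropped.

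\emph{Labeling the eggs.} Let $T=\lfloor(1+\delta)t\rfloor$. Just before a new egg is sampled in $D$, give it a uniformly random label in $\{1,\dots,T\}$ that is not used on $\mc L(D)$. The labels do not influence the process. Two eggs that are ever in a common list get different labels. Given the whole process, any two eggs get the same label with probability at most $1/(\delta t)$.

Let $yy'$ be an edge between the yolks of distinct eggs $X\ni y$ and $X'\ni y'$, where $y$ was picked first. If $yy'$ is not cut, then $y$ and $y'$ were in the same region when $y$ was picked. If it is not dropped either, then $X$ stayed in the list of the region of $y'$ until $y'$ was picked, so $X$ and $X'$ have different labels. Thus the number $\xi$ of edges joining yolk vertices with equal labels satisfies $\EE\xi\le2t/(\delta m^3)$.

Choose a label $\gamma$ uniformly and independently of everything else. List the yolk vertices with label $\gamma$ in the order in which they were picked. Replace by a blank each one that is adjacent to an earlier vertex of the list. Truncate the list, or pad it with blanks, to length $\ell$, and call the result $I$. Each pick is uniform on at least $\Delta$ vertices given the past, so $I$ is $\Delta^{-1}$-spread.

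Summed over all labels, at most $\xi$ vertices are replaced by blanks. A list has at most $m^2$ non-blank entries. So a list longer than $\ell=2m^2$ has more blanks than non-blank entries, and truncation loses at most $\xi$ further vertices in total. Therefore
$$T\,\EE w(I)\ge\frac25\left(\frac{w_0(V(G))-m}{1+\delta}-\frac{3t}{m^3}\right)-2\,\EE\xi,$$
which implies \eqref{e:goal}.
\end{proof}

\section{Coloring small graphs}\label{s:color}

In this section we prove Theorem~\ref{t:small}. We color in rounds, using one random independent set for each color, as in~\cite{GX,OAIb}. Between rounds we reweight the distribution, in the spirit of Kahn~\cite{Kahn}. The following lemma says that passing to a random subset of density $p$ multiplies the profile by almost $1/p$.

\begin{lem}\label{l:thin}
Let $I$ be a $\Lambda$-spread sequence in a small graph $G$, where $\Lambda\le m^{-30}$, and let its profile $\mu$ take values in $[1/(3t),m/t]$. Let $U\subseteq V(G)$ be a random set such that $p_v:=\PP(v\in U)\ge p\ge1/m$ for all $v$, and
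\begin{equation}\label{e:indep}
\Bigl|\PP(S\subseteq U)\big/\prod_{v\in S}p_v-1\Bigr|\le m^{-20}\qquad\text{whenever }|S|\le2\ell.
\end{equation}
Then one can assign to each outcome $U$ a $(\Lambda/p)$-spread sequence in $G[U]$, with profile $\mu_U$, so that the expected number of $v\in U$ with $\mu_U(v)<(1-1/m)\mu(v)/p_v$ is at most $t/m^2$.
\end{lem}

\begin{proof}
Let $X_v=\mathbf 1_{v\in U}/p_v$ and $X_*=1$. For a sequence $\sigma$, let $X_\sigma$ be the product of these numbers over its entries. Write $P(\sigma)=\PP(I=\sigma)$. For a possible proper initial segment $\rho$ of $I$, let $\nu_\rho$ be the conditional law of the next entry. Call $\rho$ \emph{bad} if $\sum_u\nu_\rho(u)X_u>1+m^{-4}$.

Given $U$, generate a sequence as follows. If the current segment $\rho$ is not bad, append $u$ with probability $\nu_\rho(u)X_u/(1+m^{-4})$. With the remaining probability, or if $\rho$ is bad, stop and fill the sequence with blanks. The result is $(\Lambda/p)$-spread and lies in $U$. Moreover,
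\begin{equation}\label{e:ab}
\mu_U(v)\ge(1+m^{-4})^{-\ell}(X_va_v-b_v),
\end{equation}
where $a_v=\sum_{\sigma\ni v}P(\sigma)X_{\sigma-v}$, and $b_v$ is the sum of $P(\sigma)X_\sigma$ over those $\sigma\ni v$ that have a bad initial segment.

We first bound $b_v$. If $\rho$ is a proper initial segment of $\sigma$, then
$$\EE\Bigl[X_\sigma\Bigl(\sum_u\nu_\rho(u)X_u-1\Bigr)^2\Bigr]=\sum_{u,u'}\nu_\rho(u)\nu_\rho(u')\,\EE[X_\sigma(X_u-1)(X_{u'}-1)].$$
The last expectation is zero if $u$ or $u'$ is blank. By \eqref{e:indep}, it is at most $4m^{-20}$ if $u,u'$ are distinct vertices outside $\sigma$. The other pairs have total mass at most $(2\ell+1)\Lambda$, and for them the expectation is at most $2m^2$. So the sum is at most $5m^{-20}$. Hence $\EE b_v\le\ell\cdot m^8\cdot5m^{-20}\mu(v)$, and
$$\PP\bigl(b_v>m^{-2}\mu(v)\bigr)\le10m^{-8}.$$

Next,
$$\EE[X_v(a_v-\mu(v))^2]=\sum_{\sigma,\sigma'\ni v}P(\sigma)P(\sigma')\,\EE[X_v(X_{\sigma-v}-1)(X_{\sigma'-v}-1)].$$
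If $\sigma$ and $\sigma'$ share exactly $j$ vertices, then the last expectation is at most $3m^{-20}$ for $j=1$, and at most $2m^{j-1}$ for $j\ge2$. For fixed $\sigma'$, the sequence $I$ meets $\sigma'$ with probability at most $\ell m/t$, and each further meeting has conditional probability at most $\ell^2\Lambda$. Consequently,
$$\EE[X_v(a_v-\mu(v))^2]\le3m^{-20}\mu(v)^2+\mu(v)\frac{2\ell m}t\sum_{j\ge2}(m\ell^2\Lambda)^{j-1}\le4m^{-20}\mu(v)^2.$$
As $X_v\ge1$ when $v\in U$, we get $\PP\bigl(v\in U\text{ and }a_v<(1-m^{-2})\mu(v)\bigr)\le4m^{-16}$.

If $v\in U$ and neither exceptional event occurs, then \eqref{e:ab} gives $\mu_U(v)\ge(1-1/m)\mu(v)/p_v$. Summing the two probabilities over the at most $tm$ vertices finishes the proof.
\end{proof}

\begin{lem}\label{l:nibble}
Let $\eps>0$, let $G$ be small, and let $k:V(G)\to[t/\log^4t,3t]$. Suppose that $Z\subseteq V(G)$ satisfies $\chi(G[Z])\le3t/m$, and that some $m^{-39}$-spread sequence has profile at least $1/k(v)$ at every $v\in V(G)\setminus Z$. Then $G$ has an $L$-coloring whenever $|L(v)|\ge(1+\eps)k(v)$ for all $v$.
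\end{lem}

\begin{proof}
We may assume that $\eps\le1/10$. Let $\theta=\eps/10$ and $r=\lceil2\theta^{-1}\log\log t\rceil$. Put each color independently into $\Pi_a$ with probability $(1-\theta)(1-e^{-\theta})e^{-\theta a}$, for $0\le a<r$, and otherwise into $\Pi_r$. By the Chernoff bound we can fix this partition so that, for every $v$, we have $|L(v)\cap\Pi_r|\ge\theta k(v)$, and there are sets
$$L_a(v)\subseteq L(v)\cap\Pi_a\quad\text{with}\quad|L_a(v)|=\lceil(1+\theta)\theta e^{-\theta a}k(v)\rceil\qquad(0\le a<r).$$

We maintain the following before round $a$. Only colors from $\Pi_0\cup\dots\cup\Pi_{a-1}$ have been used. The uncolored vertices are partitioned into $V_a$ and $Z_a$, with $|Z_a\setminus Z|\le at/m^2$. Finally, $G[V_a]$ has a $\Lambda$-spread sequence $I$, where $\Lambda=2^am^{-39}\le m^{-30}$, with profile exactly $\mu(v)=e^{\theta a}/k(v)\le m/t$. This holds for $a=0$ with $Z_0=Z$.

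In round $a<r$, take an independent copy $I_\gamma$ of $I$ for each $\gamma\in\Pi_a$. Color $v\in V_a$ with some $\gamma\in L_a(v)$ such that $v\in I_\gamma$, if there is one. Let $U$ be the set of vertices of $V_a$ that stay uncolored. Then
$$p_v=(1-\mu(v))^{|L_a(v)|}\in\bigl[1/2,\,e^{-(1+\theta)\theta}\bigr].$$

To check \eqref{e:indep}, let $S\subseteq V_a$ with $|S|\le2\ell$. Put $S_\gamma=\{v\in S:\gamma\in L_a(v)\}$ and $x_\gamma=\PP(I\cap S_\gamma\ne\emptyset)$, so that $\PP(S\subseteq U)=\prod_\gamma(1-x_\gamma)$. Distinct vertices $u,v$ satisfy $\PP(u,v\in I)\le2(m/t)\ell\Lambda$, and $|L_a(u)|\le t$. Therefore
$$0\le\sum_\gamma(\mu(S_\gamma)-x_\gamma)\le|S|^2\cdot2m\ell\Lambda=O(m^{-23}).$$
Also $\mu(S_\gamma)\le|S|m/t$ and $\sum_\gamma\mu(S_\gamma)\le|S|$. It follows that both $\log\PP(S\subseteq U)$ and $\sum_{v\in S}\log p_v$ equal $-\sum_\gamma\mu(S_\gamma)+O(m^{-23})$, which gives \eqref{e:indep}.

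By Lemma~\ref{l:thin}, there is an outcome with at most $t/m^2$ exceptional vertices, and we add these to $Z_a$. Since $(1-1/m)/p_v\ge e^\theta$, lowering the new profile restores our conditions for round $a+1$.

After $r$ rounds, $G[Z_r]$ has a coloring with at most $4t/m$ colors, and $\mu(v)\ge(\log^2t)/k(v)$ on $V_r$. Independently for each $\gamma\in\Pi_r$, let $I_\gamma$ be a copy of $I$ with probability $1/2$, and otherwise a uniformly random color class of $G[Z_r]$. Every uncolored vertex $v$ lies in $I_\gamma$ with probability at least $(\log^2t)/(2k(v))$. So it lies in no $I_\gamma$ with $\gamma\in L(v)\cap\Pi_r$ with probability at most $\exp(-\theta(\log^2t)/2)<1/(tm)$. Some outcome therefore completes the coloring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
We may assume that $\eps\le1/10$. Repeatedly remove independent sets of size greater than $m^2$, and apply Theorem~\ref{t:spread} to what remains. With $k_0=(5/2+\eps/3)t$, this gives a set $Z_0$ with $\chi(G[Z_0])\le2t/m$, and an $m^{-40}$-spread sequence in $G-Z_0$ with constant profile $1/k_0$. Let $k(v)=k_0p_v/(1-1/m)$.

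Let $f(R)$ be the least size of a set $Z_1$ such that some $m^{-39}$-spread sequence in $G$ has profile at least $1/k(v)$ at every $v\in R\setminus(Z_0\cup Z_1)$. By Lemma~\ref{l:thin} with $U=R\setminus Z_0$, we have $\EE f(R)\le t/m^2$. Adding or removing one vertex changes $f$ by at most one. So by the bounded differences inequality,
$$\PP(f(R)>t/m)\le\exp(-t/(2m^3))\le e^{-\sqrt t}.$$
When $f(R)\le t/m$, Lemma~\ref{l:nibble} applies to $G[R]$ with $Z=R\cap(Z_0\cup Z_1)$ and with $\eps/10$ in place of $\eps$. As $(1+\eps/10)k(v)\le(5/2+\eps)p_vt$, the theorem follows.
\end{proof}

\section{Finding tiles}\label{s:tiles}

We prove Theorem~\ref{t:tiles} in two steps. We first cover $H$ by sets of size polynomial in $t$, and then cover each of these sets by tiles.

\subsection{Sets of polynomial size}

We use two classical theorems.

\begin{thm}[Alon, Seymour and Thomas~\cite{AST}]\label{t:AST}
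In an $n$-vertex graph with no $K_t$ minor one can delete at most $t^{3/2}\sqrt n$ vertices so that every component has at most $2n/3$ vertices.
\end{thm}

Applying this repeatedly and summing a geometric series shows that, for any $N\ge1$, one can delete at most $6t^{3/2}n/\sqrt N$ vertices so that every component has at most $N$ vertices.

\begin{thm}[Beck and Fiala~\cite{BF}]\label{t:BF}
Consider finitely many real numbers, and a collection of sums of subsets of them, with each number occurring in at most $d$ sums. Then each number can be rounded up or down to an integer so that every sum changes by at most $d$.
\end{thm}

The first half of the next proof is a fragility argument of the kind studied by Dvo\v{r}\'ak~\cite{Dvo}. We include it because we need a polynomial bound.

\begin{lem}\label{l:blocks}
For every $\delta\in(0,1)$ there exists $C$ such that every graph $H$ with no $K_t$ minor and maximum degree at most $t^2$ has a family of sets $B\subseteq V(H)$, with repetitions allowed, as follows. Each $B$ satisfies $|N[B]|\le t^C$. Each vertex lies in at least $(1-\delta)\log^2t$ of the sets $B$, and in at most $(1+\delta)\log^2t$ of the sets $N[B]$.
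\end{lem}

\begin{proof}
Let $V=V(H)$, $r=\lceil10/\delta\rceil$, $C=6r+10$ and $N=t^C$. A \emph{packing} is a collection of sets whose closed neighborhoods are pairwise disjoint and have size at most $N$. We claim that for every weight function $y>0$, some packing covers all but at most $\delta y(V)/2$ of the weight.

Put $z(v)=\sum_uy(u)t^{-3\operatorname{dist}(u,v)}$. Then $z\ge y$ and $z(V)\le2y(V)$. The values of $h(v)=\lfloor\log_{t^3}z(v)\rfloor$ at adjacent vertices differ by at most one. Partition $\mathbb Z$ into intervals of $r$ consecutive integers, and call their preimages under $h$ \emph{bands}. The \emph{rim} consists of the vertices mapped to an end of an interval. By averaging, we can choose the intervals so that the rim has $z$-weight at most $2z(V)/r$.

In each band $W$, choose a set $X$ of size at most $t^{-3r-3}|W|$ so that the components of $H[W\setminus X]$ have at most $N$ vertices. Since $z$ varies by a factor of at most $t^{3r}$ on $W$, we have $z(N[X]\cap W)\le2z(W)/t$. From each component remove the rim and $N[X]$. What is left has its closed neighborhood inside that component, so these sets form a packing. It misses weight at most $(4/r+4/t)y(V)\le\delta y(V)/2$, as claimed.

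By the minimax theorem, there is a random packing that covers each vertex with probability at least $1-\delta/2$. Let $x_B$ be the probability that it contains $B$. For every $v$,
$$\sum_{B:\,v\in B}x_B\ge1-\delta/2\qquad\text{and}\qquad\sum_{B:\,v\in N[B]}x_B\le1.$$
By Theorem~\ref{t:BF}, we can round the numbers $N^2x_B$ to integers $n_B$ so that the corresponding sums change by at most $2N$. Take $n_B$ copies of each $B$, and keep each copy independently with probability $(\log^2t)/N^2$. The conclusion fails at a given vertex with probability $\exp(-\Omega(\log^2t))$. This event is independent of all but at most $2N^3$ of the others, so the Local Lemma applies.
\end{proof}

\subsection{Sparse cuts}

Theorem~\ref{t:AST} gives nothing for graphs with fewer than $t^3$ vertices, so we turn to edge cuts. Let $g=m^{1/40}$. The next lemma is close to a theorem of Krivelevich and Nenadov~\cite{KN}. We give a proof because we need the expansion to depend on $t$.

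\begin{lem}\label{l:cut}
Let $C>0$, and let $H$ be an $n$-vertex graph with no $K_t$ minor and maximum degree at most $tg$, where $tm<n\le t^C$. Then there is a set $S$ with $|S|\le n/2$ and $\e(S,V(H)\setminus S)<t|S|/g$.
\end{lem}

\begin{proof}
Suppose not. Then $H$ has minimum degree at least $t/g$, and so $E:=\e(H)\ge nt/(2g)$. Let $p=g^{-10}$ and $r=\lceil p^2E/(t\log t)\rceil$, and note that $r\ge tg^{18}$. Independently, make each vertex a \emph{terminal} with probability $p$, and give each terminal a uniformly random label in $\{1,\dots,r\}$.

The expected number of edges joining terminals with distinct labels is $(1-1/r)p^2E$. The expected number of pairs of such edges with the same two labels is at most $E^2p^4/r^2+Etgp^3/r=o(p^2E)$. Together with the Chernoff bound, this gives an outcome in which
\begin{itemize}
\item at least $p^2E/2$ pairs of distinct labels are joined by an edge,
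\item there are at most $2pn$ terminals, and
\item every vertex is adjacent to at most $2ptg$ terminals.
\end{itemize}

We connect most terminals of each label, maintaining a partition $(A,Z,D)$ of $V(H)$. Initially $Z$ is the set of terminals and $A=\emptyset$. For each label in turn, do the following.
\begin{enumerate}
\item While some $S\subseteq D$ has $|S|\le|D|/2$ and $\e(S,D\setminus S)<t|S|/(4g)$, move $S$ to $A$. Afterwards $H[D]$ has diameter $O(g^2\log n)$, which is less than $g^3/2$.
\item Declare a terminal with the current label \emph{lost} if it has no neighbor in $D$. Join the other terminals with this label to one vertex of $D$ by shortest paths through $D$, and move the vertices of these paths to $Z$.
\end{enumerate}

At all times $|Z|\le2g^3pn$ and $\e(A,D)\le t|A|/(4g)$. We claim that also $|A|\le4g^2|Z|$, and in particular $|A|\le n/10$. Indeed, if this holds before a set is moved to $A$, then afterwards $|A|\le2n/3$, and so
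$$\frac{t|A|}{2g}\le\e(A,V(H)\setminus A)\le\frac{t|A|}{4g}+tg|Z|.$$

Thus $|A\cup Z|\le10g^5pn$ at the end. Every lost terminal has at least $t/g$ neighbors, all in $A\cup Z$. So there are at most $20g^7p^2n$ lost terminals. They are incident with at most $40g^8p^3tn\le p^2E/4$ edges between terminals.

Contracting the connected sets that we built gives a minor with at most $r$ vertices and at least $p^2E/4\ge rt(\log t)/8$ edges. This contradicts Theorem~\ref{t:density}.
\end{proof}

\begin{lem}\label{l:threads}
For all $\delta,C,K>0$ there is an integer $b$ such that every graph $H$ with no $K_t$ minor, at most $t^C$ vertices and maximum degree at most $t\log^Kt$ has tiles $U_1,\dots,U_b$, with every vertex lying in at least $(1-\delta)b$ of them.
\end{lem}

\begin{proof}
Let $J=\lceil10^5C\rceil+1$, $b=\lceil J/\delta\rceil$ and $\tau=t/(2\log^5t)$. We define sets $V(H)=V_0\supseteq V_1\supseteq\cdots$.

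Given $V_i$, split it repeatedly by Lemma~\ref{l:cut} to obtain a partition $\mc P_i$ into sets of size at most $tm$. Charging each cut to its smaller side shows that at most $(t/g)|V_i|\log_2(t^C)$ edges join different sets. Let $X_i^0$ consist of the vertices incident with more than $\tau$ of these edges. For $j=1,\dots,b$, obtain $X_i^j$ from $X_i^{j-1}$ by adding the vertices of $V_i$ that have more than $\tau$ neighbors in $X_i^{j-1}$. Put $V_{i+1}=X_i^b$.

As $|X_i^j|\le(1+2\log^{K+5}t)|X_i^{j-1}|$, we have
$$|V_{i+1}|\le|V_i|(\log t)^{O(1)}/g\le t^{-1/10^5}|V_i|.$$
Hence $V_J=\emptyset$.

Fix $j\in\{1,\dots,b\}$. For a vertex $v$, let $i(v)$ be the least $i$ with $v\notin X_i^{j-1}$. Then $v\in V_{i(v)}$. Let $U_j$ be the set of vertices $v$ with $v\notin X_{i(v)}^j$. Its parts are the sets $\{v\in U_j\cap P:i(v)=i\}$ for $P\in\mc P_i$, in decreasing order of $i$.

Let $v\in U_j$ and $i=i(v)$. The neighbors $u$ of $v$ with $i(u)>i$ lie in $X_i^{j-1}$, so there are at most $\tau$ of them. As $v\notin X_i^0$, at most $\tau$ neighbors $u$ with $i(u)=i$ lie in other parts. So $U_j$ is a tile.

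Finally, if $v\notin U_j$, then $v\in X_i^j\setminus X_i^{j-1}$ for some $i<J$. For given $v$ this happens for at most $J\le\delta b$ values of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tiles}]
Choose $\delta\in(0,1)$ with $(1+\delta)/(1-\delta)^2\le1+\eps$. Apply Lemma~\ref{l:blocks} to $H$, and replace each resulting set $B$ by the $b$ tiles that Lemma~\ref{l:threads} provides in $H[B]$. These are also tiles of $H$, and they satisfy the theorem with $q=(1-\delta)^2b\log^2t$.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

\subsubsection*{Bounded degree.}

If $G$ has maximum degree at most $t\log^Kt$ for a constant $K$, then we can take $\lambda=0$ in the proof of Theorem~\ref{t:main}. No colors are then lost to higher levels. So such graphs with no $K_t$ minor are $(5/2+o(1))t$-choosable.

\subsubsection*{Odd minors.}

Steiner~\cite{SteO} proved that if all graphs with no $K_t$ minor are $f(t)$-colorable, then all graphs with no odd $K_t$ minor are $2f(t)$-colorable. By Theorem~\ref{t:main}, the latter graphs are $(7+o(1))t$-colorable.

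\subsubsection*{Further improvements.}

Our constant exceeds the one in Question~\ref{q:two} for two separate reasons.

First, Theorem~\ref{t:spread} has $5/2$ where Reed and Seymour have $2$. When yolk vertices must be random, an old egg may miss a few of the candidates. Lemma~\ref{l:egg} pays for this by placing two vertices at each end of a new egg. We do not know whether Theorem~\ref{t:spread} holds with the constant $2$. If it does, then the rest of the proof gives $(3+o(1))t$ in Theorem~\ref{t:main}.

Second, each vertex may lose about $t$ colors to neighbors on higher levels. The graphs $K_{t-2,n}$ with $n$ large show that Lemma~\ref{l:levels}(i) is asymptotically tight. To avoid this loss within our approach, one would have to show that vertices with many such neighbors need correspondingly fewer colors themselves.

\end{document}
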